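\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem*{question*}{Motivating Question}

\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Cay}{Cay}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
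\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Gross--Prasad periods and subconvexity]{Gross--Prasad periods, flag varieties,\\ and subconvexity in the level aspect}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a power saving over the convexity bound for Gross--Prasad periods on definite groups $\SO(n+1)\times\SO(n)$, in the level aspect and for every $n\geq 3$. The ramified components are principal series whose Rankin--Selberg conductor does not drop. The level is any ideal prime to a fixed finite set of places. In particular it may be prime, so that the result applies to quadratic twists. The Ichino--Ikeda conjecture, which we do not use, translates the estimate into a subconvex bound for central $L$-values.

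Two local results drive the proof. At primes dividing the level once, we show that two families of perverse sheaves on a flag variety have no common constituent, and deduce an operator norm bound over finite fields. At the other primes, a polynomial factorization controls the intersections of centralizer orbits on a quadric.
\end{abstract}

\maketitle
{\scriptsize\tableofcontents}

\section{Introduction}

\subsection{Motivation and context}
The subconvexity problem asks for a bound $L(1/2)\ll \mathcal{C}^{1/4-\delta}$, where $\mathcal{C}$ is the conductor of an $L$-function. Many central values are known or expected to be squares of periods, and the problem then becomes one about periods. This approach has been very successful for $\GL_2$ and for triple products \cite{Venkatesh,MV}, which correspond to $\SO(3)\times\SO(2)$ and $\SO(4)\times\SO(3)$. These are the first of the pairs $\SO(n+1)\times\SO(n)$ studied by Gross--Prasad \cite{GP} and Ichino--Ikeda \cite{II}.

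Nelson and Venkatesh \cite{NV} evaluated averages of such periods in every rank, for both orthogonal and unitary groups. Subconvex bounds for $\mathrm{U}(n+1)\times\mathrm{U}(n)$ were then obtained by Nelson \cite{Nelson} in the spectral aspect, by Marshall \cite{Marshall} for powers of a fixed prime, and by Hu--Nelson \cite{HN} for levels $\fp^{2m}$ with $\fp$ varying. Nelson \cite{NelsonGL} also treated standard $L$-functions of $\GL_n$ in the spectral aspect.

These bounds have two limitations that concern us. First, they do not cover orthogonal groups. Their geometric input uses the centre of $\mathfrak{gl}_n$, which has no counterpart in $\mathfrak{so}_n$. Second, a varying prime must occur to an even power. Hu and Nelson pose the removal of this restriction as an open problem, and point out that it excludes quadratic twists \cite[Section 1]{HN}.

\begin{question*}
Do periods on $\SO(n+1)\times\SO(n)$ satisfy a subconvex bound in the level aspect, in every rank and with no condition on the factorization of the level?
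\end{question*}

\subsection{Overview of main results}\label{ss:overview}
We show that they do, for definite groups and principal series ramification without conductor dropping. The following data are fixed throughout:
\begin{itemize}
\item a totally real field $F$ with adele ring $\A$, and a totally positive definite quadratic space $V$ over $F$ of dimension $n+1\geq 4$;
\item a vector $e\in V$ with $\ip{e}{e}=1$, the space $W:=e^{\perp}$, and the groups $G:=\SO(V)$ and $H:=\SO(W)$;
\item a lattice $\Lambda=\cO_Fe\oplus\Lambda_W$ with $\Lambda_W\subseteq W$, and its local stabilizers $K_\fp\subseteq G(F_\fp)$ and $K_{H,\fp}\subseteq H(F_\fp)$;
\item a finite set $S$ of places containing those that are real or dyadic and those where $\Lambda$ is not unimodular;
\item a self-adjoint idempotent $f_S\in C_c^{\infty}(G(F_S))$, such as the projector onto vectors of bounded weight and fixed level at $S$;
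\item a number $0\leq\vartheta<1/2$.
\end{itemize}
We take $S$ so large that $H(\A)=H(F)H(F_S)\prod_{\fp\notin S}K_{H,\fp}$, and that some $\gamma_0\in G(F)$ with $\gamma_0e=-e$ lies in $K_\fp$ for all $\fp\notin S$. Haar measures give $K_\fp$ and $K_{H,\fp}$ volume one for $\fp\notin S$. Put $[H]:=H(F)\backslash H(\A)$ and
$$d:=\rk(G)\rk(H).$$
For smooth vectors $\phi,\varphi$ in tempered representations of $G(F_v)$ and $H(F_v)$, the integral
$$\alpha_v(\phi,\varphi):=\int_{H(F_v)}\ip{h\phi}{\phi}\overline{\ip{h\varphi}{\varphi}}\,dh$$
converges absolutely \cite{II}. We write $\alpha_S$ for the same integral over $H(F_S)$.

\begin{definition}\label{def:stable}
Let $\fq$ be an ideal prime to $S$. A pair of automorphic representations $\pi$ of $G$ and $\sigma$ of $H$ is \emph{stable of level $\fq$} if the following hold.
\begin{itemize}
\item[(i)] Both are tempered at $S$, and $\alpha_S$ is not identically zero.
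\item[(ii)] At primes $\fp\notin S$ not dividing $\fq$ both are unramified, and the Satake parameters of $\sigma_\fp$ have absolute value at most $(\mathrm{N}\fp)^{\vartheta}$.
\item[(iii)] If $\fp^c$ exactly divides $\fq$ and $c\geq1$, then $G$ and $H$ split at $\fp$, and $\pi_\fp$ and $\sigma_\fp$ are irreducible principal series induced from unitary characters $(\chi_i)$ and $(\eta_j)$. These characters have conductor dividing $\fp^c$, and every $\chi_i\eta_j^{\pm1}$ has conductor exactly $\fp^c$.
\end{itemize}
\end{definition}

The $\chi_i$ need not be distinct, nor need the $\eta_j$. We shall see that $\alpha_\fp\neq0$ for $\fp\mid\fq$. Multiplicity one \cite{AGRS,Waldspurger} therefore defines a number $\cL(\pi,\sigma)$ by
\begin{equation}\label{eq:L}
\Big|\int_{[H]}\phi\,\overline{\varphi}\Big|^2=\cL(\pi,\sigma)\,\alpha_S(\phi_S,\varphi_S)\prod_{\fp\mid\fq}\alpha_\fp(\phi_\fp,\varphi_\fp),
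\end{equation}
where $\phi\in\pi$ and $\varphi\in\sigma$ are pure tensors whose remaining components are spherical unit vectors.

Set $Q:=\mathrm{N}\fq$. The Ichino--Ikeda conjecture identifies $\cL(\pi,\sigma)$ with the partial $L$-value $L(1/2,\pi\times\sigma)$, up to constants and values of $L$-functions at positive integers. This $L$-function has degree $4d$, and its conductor outside $S$ is $Q^{4d}$. The convexity exponent is thus $d$.

\begin{theorem}\label{thm:main}
Let $(\pi,\sigma)$ be stable of level $\fq$. If $\phi_S\in\pi_S$ and $\varphi_S\in\sigma_S$ are smooth unit vectors with $\pi_S(f_S)\phi_S=\phi_S$, then
$$\cL(\pi,\sigma)\,\alpha_S(\phi_S,\varphi_S)\ll Q^{\,d-\delta},\qquad\delta:=\frac{1-2\vartheta}{24n(n+4)}.$$
The implied constant depends only on the fixed data.
\end{theorem}

Given a quadratic Hecke character $\omega$, let $\sigma_\omega$ be the twist of $\sigma$ by the composite of $\omega$ with the spinor norm.

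\begin{corollary}\label{cor:twists}
Fix $\pi$ and $\sigma$, everywhere tempered and unramified outside $S$. Let $\omega$ be a quadratic character whose conductor $\fq$ is prime to $S$. Suppose that $\alpha_S\neq0$ for $(\pi,\sigma_\omega)$, and that at each $\fp\mid\fq$ the groups split and $\pi_\fp,\sigma_\fp$ are irreducible principal series. Then
$$\cL(\pi,\sigma_\omega)\ll_{\pi,\sigma}Q^{\,d-1/(24n(n+4))}.$$
\end{corollary}

Prime levels depend on a statement about finite groups. Let $\F$ be a field with $q$ elements, $q$ odd, and take $G\supseteq H$ split over $\F$. Let $I(\chi)$ and $I(\eta)$ be the principal series of $G(\F)$ and $H(\F)$ attached to characters $(\chi_i)$ and $(\eta_j)$ of $\F^\times$. The open $H$-orbit on the product of the two flag varieties gives an $H(\F)$-map $\iota:I(\eta)\to I(\chi)$ with $\|\iota^*\iota\|\gg_n q^d$; see Subsection \ref{ss:finite}.

\begin{theorem}\label{thm:finite}
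Suppose that $\chi_i\neq\eta_j^{\pm1}$ for all $i,j$, and that the characteristic of $\F$ is large in terms of $n$. Then $\|\iota^*g\,\iota\|\ll_n q^{\,d-1/4}$ for every $g\in G(\F)$ with $ge\neq\pm e$.
\end{theorem}

\subsection{Relation to other research}
Our global argument follows the amplified relative trace method of \cite{Nelson,Marshall,HN}, with an amplifier of the kind used in \cite{IS}. Stable elements and their test vectors come from \cite{NV,HN}, and Theorem \ref{thm:volume} is an orthogonal version of the volume bound in \cite{HN}, proved differently. The open orbit of Subsection \ref{ss:flags} is familiar from \cite{KMS}. The device of enlarging a support by intertwining functors is due to Beilinson--Bernstein \cite{BB}.

Theorem \ref{thm:main} is a statement about periods. The Ichino--Ikeda conjecture for orthogonal groups is open in general (see \cite{MW} for recent progress), so the corresponding bound for $L$-values is conditional on it.

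\subsection{Organization}
Section \ref{s:prelim} isolates the local input that we need, under the name \emph{test datum}. Section \ref{s:tame} proves Theorem \ref{thm:finite} and constructs test data when $c=1$. Section \ref{s:wild} constructs them for all $c\geq2$, even or odd. Section \ref{s:global} deduces Theorem \ref{thm:main} and Corollary \ref{cor:twists}.

\section{Conventions and preliminaries}\label{s:prelim}

\subsection{The local setting}
We use the letters $V,W,e,G,H$ over any field of characteristic other than $2$, and write $\fg,\fh$ for the Lie algebras. Let $\cB$ and $\cB_H$ be the flag varieties, and put $d_H:=\dim\cB_H$. Then
\begin{equation}\label{eq:dims}
\dim\cB=d,\qquad\dim H=d+d_H,\qquad\dim G=2d+\rk G,\qquad\rk G+\rk H=n.
\end{equation}

When working at a prime $\fp\notin S$ we drop the subscript $\fp$. We then write $k,\fo,\varpi,\F$ for the completion, its integers, a uniformizer and the residue field, with $|\varpi|^{-1}=q=\#\F$. The lattice $\Lambda$ gives a $K$-invariant norm $\|\cdot\|$ on $V$. The principal congruence subgroups modulo $\fp^m$ are $K(m)$ and $K_H(m)$. For $m\geq1$, the Cayley transform $\Cay(X):=(1+X)(1-X)^{-1}$ is a bijection $\fp^m\fg(\fo)\to K(m)$. Implied constants in local statements depend only on $n$ and $F$.

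For $g\in G$, let $w(g)$ denote the $W$-component of $g^{-1}e$. It vanishes exactly when $ge=\pm e$.

\subsection{Generic pairs of flags}\label{ss:flags}
Assume that $G$ and $H$ are split. A point $x\in\cB$ is a maximal isotropic flag in $V$, taken in a fixed family if $\dim V$ is even. Let $\ell(x)$ be its line. If $\ell(x)\not\subseteq W$, then $\ell(x)$ is spanned by $e+e_1$ for a unique $e_1\in W$, and $\ip{e_1}{e_1}=-1$. The space $W':=W\cap e_1^\perp$ maps isomorphically to $\ell(x)^\perp/\ell(x)$, so the rest of $x$ amounts to a flag $x'$ in $W'$.

We call $(x,y)\in\cB\times\cB_H$ \emph{generic} if $\ell(x)\not\subseteq W$ and $(y,x')$ is generic for $W\supseteq W'$, with the form negated. The recursion stops when the smaller space has dimension one, where the only pair is declared generic. Call a cocharacter \emph{elementary} if it acts by $t$ and $t^{-1}$ on two dual isotropic lines and trivially on their orthogonal complement.

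\begin{lemma}\label{lem:flags}
Generic pairs exist over the base field, and $H$ permutes them simply transitively. No non-zero element of $\fh$ preserves a generic pair. Every other pair is fixed by an elementary cocharacter of $H$.
\end{lemma}

\begin{proof}
Isotropic vectors span $V$, so some isotropic line is not in $W$. By Witt's theorem $H$ is transitive on such lines. The stabilizer of one of them is $\SO(W')$ in $H$ and $\mathfrak{so}(W')$ in $\fh$. Induction on $n$ now gives every assertion about pairs with $\ell(x)\not\subseteq W$.

If $\ell(x)\subseteq W$, then the stabilizers of $\ell(x)$ and $y$ in $H$ share a maximal torus. The line $\ell(x)$ is a weight line for this torus. The corresponding elementary cocharacter fixes $y$ and acts trivially on $\ell(x)^\perp/\ell(x)$, so it fixes $x$.
\end{proof}

By \eqref{eq:dims}, the generic pairs form an open orbit $\cO\cong H$. We always choose Borel subgroups $B\subseteq G$ and $B_H\subseteq H$ forming a generic pair, so that $\fg=\fb\oplus\fb_H$. The split pair $V\supseteq W$ is unique up to isomorphism, and all these objects can be defined over $\Z[1/2]$.

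\subsection{Test data}
Let $\pi$ and $\sigma$ be tempered representations of $G(k)$ and $H(k)$. Given a function $f$ on $G(k)$ and a compact open subgroup $U\subseteq K_H$, let $f^\sharp(g)$ be the norm of the operator on $L^2(U)$ with kernel $f(h_1^{-1}gh_2)$. Here $U$ carries its probability measure, as does the group $\cT$ below.

\begin{definition}\label{def:datum}
A \emph{test datum of level $c$} consists of non-zero finite-dimensional spaces of smooth vectors $\pi^0\subseteq\pi$ and $\sigma^0\subseteq\sigma$, compact subgroups $U,\cT\subseteq K_H$ preserving $\sigma^0$ with $U$ open, a locally constant positive definite function $f$ supported in $K$, and a number $a>0$. We require the following, where $\Pi$ is the orthogonal projection onto $\pi^0$.
\begin{itemize}
\item[(T1)] $\ip{\pi(f)\phi}{\phi}\geq\|\Pi\phi\|^2$ for all $\phi\in\pi$.
\item[(T2)] For each unit vector $\varphi\in\sigma^0$, the sum of $\alpha(\phi,\varphi)$ over an orthonormal basis of $\pi^0$ equals $a$.
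\item[(T3)] $\int_{K_H}f^\sharp(hg)\,dh\ll a\,q^{cd}$ for all $g\in K$.
\item[(T4)] $\int_{\cT}\int_{K_H}f^\sharp(hgt)\,dh\,dt\ll a\,q^{c(d-1/(12n))}\|w(g)\|^{-2}$ for all $g\in K$ with $w(g)\neq0$.
\end{itemize}
\end{definition}

\begin{lemma}\label{lem:positive}
Let $J\subseteq K$ be an open subgroup, and let $\kappa\subseteq\pi$ be a finite-dimensional $J$-stable space of smooth vectors containing $\pi^0$. Then
\begin{equation}\label{eq:f}
f(g):=\frac{\dim\kappa}{\vol J}\;\overline{\tr(\pi(g)\Pi)}\;1_J(g)
\end{equation}
is positive definite and satisfies \emph{(T1)}. Moreover, $f^\sharp(g)\leq f^\sharp(1)$ for all $g$.
\end{lemma}

\begin{proof}
On $J$, the function $f$ is a positive combination of diagonal matrix coefficients, so it is positive definite. The bound on $f^\sharp$ is the Cauchy--Schwarz inequality for the kernel $f(g_1^{-1}g_2)$.

Let $x\in\kappa$. The mean over $J$ of $\ip{g\phi}{\phi}\overline{\ip{gx}{x}}$ is the squared norm of the $J$-invariant part of $\phi\otimes\overline{x}$. The identity tensor of $\kappa$ is invariant and has squared norm $\dim\kappa$, so this mean is at least $|\ip{\phi}{x}|^2/\dim\kappa$. Summing over an orthonormal basis of $\pi^0$ gives (T1).
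\end{proof}

\section{Perverse sheaves and primes of exponent one}\label{s:tame}

\subsection{The functor $\Phi$}
In this subsection and the next we work over $\C$. Here $\chi_i$ and $\eta_j$ denote rank one local systems of finite order on $\C^\times$, subject to
\begin{equation}\label{eq:nodrop}
\chi_i\not\cong\eta_j^{\pm1}\quad\text{for all }i,j.
\end{equation}
This condition is preserved by the Weyl group of $G$.

Regard $\chi$ as a local system on the Cartan torus. Let $D_\chi(\cB)$ be the constructible derived category of $\chi$-equivariant complexes on the torus bundle $G/[B,B]\to\cB$. We view its objects as twisted complexes on $\cB$. A local section of the bundle turns them into ordinary complexes, so perversity, supports and singular supports have their usual meaning. All perverse sheaves below are of geometric origin in the sense of \cite[6.2.4]{BBD}, a class preserved by the operations that we use.

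The orbit $\cO\cong H$ carries a tautological section of both torus bundles. Let $\cK$ be the $(\chi,\eta^{-1})$-twisted sheaf on $\cB\times\cB_H$ obtained by extending the constant sheaf on $\cO$ by zero. With $p_1,p_2$ the projections, define
$$\Phi=\Phi_\chi:D_\eta(\cB_H)\to D_\chi(\cB),\qquad\Phi(\cF):=Rp_{1*}(\cK\otimes p_2^*\cF)[d].$$

\begin{lemma}\label{lem:clean}
Every $H$-equivariant $(\chi,\eta^{-1})$-twisted complex on $\cB\times\cB_H$ is a direct sum of shifts of $\cK$. The functor $\Phi$ takes simple perverse sheaves to semisimple perverse sheaves. Its left adjoint is
$$\Psi(\cP)=R(p_2|_\cO)_!\,(p_1|_\cO)^*\cP\,[d].$$
\end{lemma}

\begin{proof}
A point outside $\cO$ is fixed by an elementary cocharacter, by Lemma \ref{lem:flags}. The twist restricts to this cocharacter as some $\chi_i^{\pm1}\eta_j^{\pm1}$, which is non-trivial. An equivariant complex therefore has zero stalk there. As $\cO$ is a free orbit, the first assertion follows.

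In particular, the $!$- and $*$-extensions from $\cO$ of the constant sheaf agree. Locally over $\cB_H$, the action of $H$ makes $\cO$ and $\cK$ constant in the $\cB_H$-direction. By the K\"unneth formula, the two extensions of $(p_2|_\cO)^*\cF$ also agree. Hence $\Phi(\cF)$ is both the $!$- and the $*$-image of $(p_2|_\cO)^*\cF[d]$ under $p_1|_\cO$.

The map $p_2|_\cO$ is smooth of relative dimension $d$, which gives the formula for $\Psi$. The map $p_1|_\cO$ is affine, so $\Phi$ is $t$-exact by Artin's theorem \cite[4.1]{BBD}. Finally, let $\cF$ be simple. Then $\cK\otimes p_2^*\cF[d]$ is the intermediate extension of a simple perverse sheaf, and $\Phi(\cF)$ is semisimple by the decomposition theorem \cite[6.2.5]{BBD}.
\end{proof}

\subsection{The absence of common constituents}
Each $\xi\in V$ with $\ip{\xi}{\xi}=1$ defines an irreducible divisor
$$Z_\xi:=\{x\in\cB:\ell(x)\perp\xi\}.$$
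Isotropic vectors span $\xi^\perp$, so $Z_\xi=Z_e$ only if $\xi=\pm e$.

\begin{lemma}\label{lem:divisors}
Every complex $\Phi(\cF)$ has zero stalks along $Z_e$. If $\xi\neq\pm e$, then its cohomology sheaves are locally constant near a general point of $Z_\xi$.
\end{lemma}

\begin{proof}
The first assertion holds because $\cO$ does not meet $Z_e\times\cB_H$.

For the second we use the standard bounds on singular supports \cite[Section 5.4]{KS}. Let $\mu$ denote the moment maps of $T^*\cB$ and $T^*\cB_H$ with values in $\fh^*\cong\fh$. As $\cK$ is equivariant, each covector $(\zeta_1,\zeta_2)$ in its singular support satisfies $\mu(\zeta_1)+\mu(\zeta_2)=0$. Thus $\mu(\zeta_1)$ is nilpotent, and $\zeta_1=0$ forces $\zeta_2=0$. The second fact shows that the tensor product $\cK\otimes p_2^*\cF$ is non-characteristic. Since $p_1$ is proper, $\mu$ takes nilpotent values on the singular support of $\Phi(\cF)$.

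This singular support is a finite union of conormal varieties. It therefore suffices to exclude the conormal variety of $Z_\xi$. Write $\xi=se+w$ with $w\in W$, and take $x\in Z_\xi\setminus Z_e$ with $\ell(x)$ spanned by $e+e_1$. The conormal direction at $x$ gives the functional $X\mapsto\ip{Xe_1}{w}$ on $\fh$, which corresponds to a non-zero multiple of $e_1\wedge w$. We have
$$\ip{e_1}{e_1}=-1,\qquad\ip{e_1}{w}=-s,\qquad\ip{w}{w}=1-s^2.$$
The Gram determinant of $e_1,w$ is $-1$. So $e_1\wedge w$ generates the rotations of a non-degenerate plane, and is not nilpotent.
\end{proof}

\begin{proposition}\label{prop:disjoint}
Let $g\in G$ satisfy $ge\neq\pm e$, and let $\cF,\cF'$ be simple perverse sheaves in $D_\eta(\cB_H)$. Then $g_*\Phi(\cF)$ and $\Phi(\cF')$ have no simple summand in common.
\end{proposition}

\begin{proof}
Suppose otherwise. Allowing $\chi$ to range over its Weyl group orbit, choose a common simple summand $\cP$ whose support $Y$ has maximal dimension. We claim that $Y=\cB$.

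If not, there is a simple reflection $r$ such that $Y$ is not a union of fibres of the associated $\mathbb{P}^1$-fibration $p_r$. Then $p_r|_Y$ is generically finite. Let $I_r:D_\chi(\cB)\to D_{r\chi}(\cB)$ be the intertwining functor, defined by $!$-integration over flags in relative position $r$. At a general point of $p_r^{-1}(p_r(Y))$, the stalk of $I_r\cP$ is a finite direct sum of non-zero stalks of $\cP$. So the support of $I_r\cP$ has dimension greater than $\dim Y$.

On the other hand, $I_r$ commutes with the action of $G$. The kernel of $I_r\Phi_\chi$ is thus $H$-equivariant, and Lemma \ref{lem:clean} shows $I_r\Phi_\chi$ to be a direct sum of shifts of $\Phi_{r\chi}$. Hence $I_r\cP$ is a direct sum of shifts of simple perverse sheaves, each occurring in both $g_*\Phi_{r\chi}(\cF)$ and $\Phi_{r\chi}(\cF')$. This contradicts maximality and proves the claim.

Now put $\xi:=ge$ and apply Lemma \ref{lem:divisors}. As a summand of $g_*\Phi(\cF)$, the sheaf $\cP$ vanishes along $gZ_e=Z_\xi$. As a summand of $\Phi(\cF')$, it is locally constant near a general point of $Z_\xi$. It therefore vanishes on a non-empty open set, contradicting $Y=\cB$.
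\end{proof}

\begin{corollary}\label{cor:amplitude}
If $ge\neq\pm e$, then $\Theta_g:=\Psi g_*\Phi$ maps ${}^pD^{\leq0}$ into ${}^pD^{\leq-1}$.
\end{corollary}

\begin{proof}
It suffices to consider a simple perverse sheaf $\cF$. Suppose that the top perverse cohomology of $\Theta_g\cF$ lies in degree $i\geq0$, and let $\cF'$ be a simple quotient of it. Adjunction gives a non-zero map $g_*\Phi(\cF)\to\Phi(\cF')[-i]$. This is excluded by Lemma \ref{lem:clean} if $i>0$, and by Proposition \ref{prop:disjoint} if $i=0$.
\end{proof}

\subsection{Passage to finite fields}\label{ss:finite}
We use a standard specialization principle for multiplicative character sums (cf.\ \cite{Katz}).

\begin{lemma}\label{lem:specialize}
Let $X\to Y$ be a smooth quasi-projective morphism of schemes of finite type over $\Z$, and let $u:X\to\mathbb{G}_m^n$ be a morphism. There is a constant $C$ with the following property. Let $\F$ be a finite field of characteristic greater than $C$, and let $y\in Y(\F)$. Then there are a point $y'\in Y(\C)$ and an injective homomorphism $\rho\mapsto\rho'$ from characters of $\F^\times$ to rank one local systems on $\C^\times$ such that
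$$\dim H_c^i(X_{\overline{y}},u^*\mathcal{E}_\rho)=\dim H_c^i(X_{y'}(\C),u^*\rho')\leq C$$
for all $i$ and all $n$-tuples $\rho$ of characters. Here $\mathcal{E}_\rho$ is the $l$-adic Kummer sheaf of $\rho$.
\end{lemma}

\begin{proof}
Subschemes of $Y$ lying over finitely many primes are discarded by increasing $C$. By Noetherian induction, we may assume that $Y$ is integral and flat over $\Z$, and we may shrink it. Resolution of singularities on the generic fibre then lets us assume that $X$ is the complement of a relative normal crossings divisor in a smooth proper $Y$-scheme. Let $y'$ be given by a complex embedding of the function field of $Y$.

Put $M:=\#\F-1$ and $Y':=Y\otimes\Z[\zeta_M,1/(Ml)]$. Kummer sheaves of order dividing $M$ are defined over $Y'$ and are tame along the divisor. Their higher direct images with compact support are therefore lisse on $Y'$ \cite[Th.\ finitude, Appendice]{SGA}. A point of $Y'$ over $y$ is a specialization of a point over the generic point of $Y$, and the latter is the image of a complex point over $y'$. Proper base change and comparison with singular cohomology give the equality of dimensions. These dimensions are bounded because the manifold $X_{y'}(\C)$ has the homotopy type of a fixed finite complex.
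\end{proof}

Return to the setting of Theorem \ref{thm:finite}. The space $I(\chi)$ is spanned by unit vectors $\delta_g$, $g\in G(\F)$, with $g'\delta_g=\delta_{g'g}$ and $\delta_{gb}=\chi(b)\delta_g$ for $b\in B(\F)$. Distinct cosets give orthogonal vectors. Define $\delta_h^H\in I(\eta)$ likewise, and set
$$\iota(\varphi):=\sum_{h\in H(\F)}\ip{\varphi}{\delta_h^H}\,\delta_h.$$
This map commutes with $H(\F)$. Its matrix has an entry of modulus one at each point of $\cO(\F)$ and zeros elsewhere, so $\tr(\iota^*\iota)=\#H(\F)$. Dividing by $\dim I(\eta)$ gives
\begin{equation}\label{eq:lower}
\|\iota^*\iota\|\geq\#B_H(\F)\gg q^d.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
Put $M_g:=\iota^*g\,\iota$ and $j:=2d_H$. For $i\in\Z/2j\Z$, let $g_i$ be $g$ if $i$ is odd and $g^{-1}$ if $i$ is even. Let $X_g$ be the variety of tuples $(x_i,y_i)\in(\cB\times\cB_H)^{2j}$ for which all pairs $(x_i,y_{i-1})$ and $(g_ix_i,y_i)$ are generic. Write these pairs as $h_i(B,B_H)$ and $h_i'(B,B_H)$ with $h_i,h_i'\in H$. Expanding the trace gives
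\begin{equation}\label{eq:moment}
\tr\big((M_g^*M_g)^j\big)=\sum_{X_g(\F)}\ \prod_i\chi(h_i'^{-1}g_ih_i)\,\eta(h_{i+1}^{-1}h_i').
\end{equation}
The summand is the pullback of $(\chi,\eta)$ along a morphism $u:X_g\to\mathbb{G}_m^n$. The $X_g$ form a smooth family over the open subscheme $\{ge\neq\pm e\}$ of $G_{\Z[1/2]}$, so Lemma \ref{lem:specialize} applies. It produces a complex point $g$ with $ge\neq\pm e$ and local systems satisfying \eqref{eq:nodrop}.

Over $\C$, let $\cF_y$ be the skyscraper sheaf at $y\in\cB_H$. The complex $(\Theta_{g^{-1}}\Theta_g)^j\cF_y$ lies in ${}^pD^{\leq-2j}$ by Corollary \ref{cor:amplitude}, so its stalks lie in degrees at most $-2j$. By base change, its stalk at $y$ is the compactly supported cohomology of $u^*(\chi,\eta)$ on the fibre $\{y_0=y\}$ of $X_g$, shifted by $4jd$. The Leray spectral sequence for $y_0:X_g\to\cB_H$ now gives
$$H_c^i(X_g,u^*(\chi,\eta))=0\quad\text{for }i>4jd-2j+2d_H.$$
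The same vanishing holds over $\overline{\F}$, with bounded Betti numbers. The Lefschetz trace formula and Deligne's bound on weights \cite[3.3.1]{Deligne} show that \eqref{eq:moment} is $O(q^{2jd-j+d_H})$. This bounds $\|M_g\|^{2j}$, and $(j-d_H)/(2j)=1/4$.
\end{proof}

\subsection{The test datum for $c=1$}
\begin{proposition}\label{prop:tame}
A local pair as in Definition \emph{\ref{def:stable}(iii)} with $c=1$ has a test datum of level $1$.
\end{proposition}

\begin{proof}
Restrict the inducing characters to $\fo^\times$ and view them on $\F^\times$. We then have $\pi^{K(1)}=I(\chi)$ and $\sigma^{K_H(1)}=I(\eta)$, with $\chi_i\neq\eta_j^{\pm1}$. Let $\sigma^0$ be an irreducible subrepresentation of the top eigenspace of $\iota^*\iota$, and put $\pi^0:=\iota(\sigma^0)$. Take $U:=K_H$, $\cT:=\{1\}$ and $a:=1/\dim\sigma^0$. Define $f$ by \eqref{eq:f} with $J:=K$ and $\kappa:=I(\chi)$, so that (T1) holds.

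The part of $\alpha$ over $K_H$ contributes $a$ to (T2), by Schur orthogonality. Every other double coset is $K_H\nu(\varpi)K_H$ for a non-trivial cocharacter $\nu$ of $H$ over $\fo$. Its contribution to $\alpha(\phi,\varphi)$ is a multiple of $\ip{\nu(\varpi)z}{z}$, where $z\in I(\chi)\otimes\overline{I(\eta)}$ is the $K_H$-average of $\phi\otimes\overline{\varphi}$.

Let $N\subseteq G$ and $N_H\subseteq H$ be the unipotent subgroups contracted by $\nu$. Conjugation by $\nu(\varpi)$ sends $N(\fo)$ into $K(1)$ and $N_H(\fo)$ into $K_H(1)$. We may therefore replace the first $z$ by its projection $z'$ to $I(\chi)^{N}\otimes\overline{I(\eta)^{N_H}}$. Let $V_1\subseteq W$ be the highest weight space of $\nu$. The vector $z'$ is invariant under $\GL(V_1)(\F)$. By Mackey's formula, this group acts on $I(\chi)^N$ through principal series induced from characters among the $\chi_i^{\pm1}$, and on $I(\eta)^{N_H}$ through ones induced from the $\eta_j^{\pm1}$. These have no common constituent. Hence $z'=0$, proving (T2).

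Schur orthogonality also gives
$$f^\sharp(g)=a\dim\kappa\,\|\Pi\pi(g)\Pi\|,\qquad g\in K.$$
This function is $K_H$-bi-invariant and $\dim\kappa\ll q^d$, which gives (T3). Condition (T4) follows from (T3) if $\|w(g)\|<1$, and also for the finitely many primes of small residue characteristic. In all other cases, Theorem \ref{thm:finite} and \eqref{eq:lower} give $\|\Pi\pi(g)\Pi\|\ll q^{-1/4}$, and (T4) follows.
\end{proof}

\section{Centralizer orbits and primes of higher exponent}\label{s:wild}

\subsection{Stable elements}
An element $\tau\in\fg(\fo)$ is determined by $b:=\tau e\in\Lambda_W$ and its compression $A\in\fh(\fo)$, through
$$\tau x=Ax-\ip{b}{x}e,\qquad x\in W.$$
One of the characteristic polynomials $\det(z-\tau)$ and $\det(z-A)$ has odd degree and is divisible by $z$. We call $\tau$ \emph{stable} if the two polynomials become coprime modulo $\fp$ once this one factor is removed.

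\begin{lemma}\label{lem:frame}
Let $\tau$ be stable and $m\geq1$.
\begin{itemize}
\item[(i)] Either $b,Ab,\ldots,A^{n-1}b$ is a basis of $\Lambda_W$, or $b,Ab,\ldots,A^{n-2}b$ is a basis of a unimodular sublattice.
\item[(ii)] If $h\in H(k)$ and $h\tau_1h^{-1}=\tau_2$ with $\tau_1,\tau_2\in\tau+\fp^m\fg(\fo)$, then $h\in K_H(m)$.
\item[(iii)] No non-zero element of $\fh(\F)$ commutes with $\tau$ modulo $\fp$.
\end{itemize}
\end{lemma}

\begin{proof}
Over $\F$, let $R\subseteq W$ be the orthogonal complement of all the $A^ib$. Both $\tau$ and $A$ preserve $R$, and they agree there. The greatest common divisor of their characteristic polynomials divides $z$, so $R$ is zero or a line killed by both. Such a line is not isotropic. Otherwise both operators would also vanish on the quotient by $R^\perp\supseteq R$, and $z^2$ would divide both polynomials. This proves (i).

An element as in (iii) kills every $A^ib$. It is skew and of rank at most one, hence zero.

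In the second case of (i), append the cross product of the $n-1$ vectors, taken with respect to a generator of $\bigwedge^n\Lambda_W$. In either case we obtain a basis of $\Lambda_W$ given by $H$-equivariant integral polynomials in $\tau$. The bases attached to $\tau_1$ and $\tau_2$ are congruent modulo $\fp^m$, and $h$ carries the first to the second. This proves (ii).
\end{proof}

\subsection{A factorization identity and the volume bound}
Fix a stable $\tau$ and $m\geq1$. Let $\cT$ be the centralizer of $A$ in $K_H$, and put
$$\Xi:=\{ge:g\in K,\ g^{-1}\tau g\equiv\tau\bmod\fp^m\}.$$
For $\xi=se+w\in\Lambda$ with $w\in W$, consider the following Laurent series in $z^{-1}$:
$$R(z):=(z-A)^{-1},\qquad\theta(z):=z+\ip{b}{R(z)b},\qquad\beta_\xi(z):=s-\ip{b}{R(z)w}.$$

\begin{lemma}\label{lem:factor}
If $\xi=se+w\in\Xi$, then
\begin{equation}\label{eq:factor}
\beta_\xi(z)\beta_\xi(-z)\equiv1-\theta(z)\ip{w}{R(z)w}\pmod{\fp^m}.
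\end{equation}
Moreover, $\|w\|^2\leq\max(\|Aw\|,q^{-m})$.
\end{lemma}

\begin{proof}
The solution of $(z-\tau)(te+x)=\xi$ with $x\in W$ is $t=\beta_\xi(z)/\theta(z)$ and $x=R(z)(w+tb)$. Since $A$ is skew, $\beta_\xi(-z)=s+\ip{w}{R(z)b}$. Hence
$$\ip{\xi}{(z-\tau)^{-1}\xi}=\ip{w}{R(z)w}+\beta_\xi(z)\beta_\xi(-z)/\theta(z).$$
For $\xi\in\Xi$, the left side is congruent to its value at $e$, which is $1/\theta(z)$. This gives \eqref{eq:factor}.

Let $\mathfrak{a}$ be the ideal generated by $\fp^m$ and the coordinates of $Aw$. Modulo $\mathfrak{a}$ we have $R(z)w\equiv w/z$, so \eqref{eq:factor} reads
$$s^2-\ip{b}{w}^2z^{-2}\equiv1-\ip{w}{w}\Big(1+\sum_{i\geq0}\ip{b}{A^ib}z^{-i-2}\Big).$$
As $n\geq3$, the vector $Ab$ belongs to the basis in Lemma \ref{lem:frame}(i). Unimodularity makes some $\ip{b}{A^ib}$ with $i\geq1$ a unit. Comparing coefficients gives first $\ip{w}{w}\in\mathfrak{a}$ and then $\ip{b}{w}^2\in\mathfrak{a}$. We also have $\ip{A^ib}{w}\in\mathfrak{a}$ for $i\geq1$. Thus the projection of $w$ to the lattice in Lemma \ref{lem:frame}(i) has squared norm at most $|\mathfrak{a}|$. If there is a remaining coordinate, its square lies in $\mathfrak{a}$ because $\ip{w}{w}$ does.
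\end{proof}

The right side of \eqref{eq:factor} is constant along $\cT$-orbits, and a polynomial has few factorizations. The next lemma makes the latter fact quantitative. Polynomials carry the Gauss norm.

\begin{lemma}\label{lem:roots}
Let $P_0\in\fo[z]$ have degree at most $n$, and let $0<\epsilon<1$. The polynomials $P\in\fo[z]$ of degree at most $n$ with $\|P(z)P(-z)-P_0(z)P_0(-z)\|\leq\epsilon$ lie in at most $2(2n)^n$ balls of radius $\epsilon^{1/(2n)}$.
\end{lemma}

\begin{proof}
If $\|P_0\|^2\leq\epsilon$, then every solution has norm at most $\epsilon^{1/2}$. Otherwise every solution has norm $\|P_0\|$. Rescaling reduces us to $\|P_0\|=1$, because $\|P_0\|(\epsilon/\|P_0\|^2)^{1/(2n)}\leq\epsilon^{1/(2n)}$.

Pass to binary forms over $\overline{k}$, and factor $P_0(z)P_0(-z)=l_1\cdots l_{2n}$ into linear forms of norm one. Write $\approx$ for equality up to $\epsilon^{1/(2n)}$. Let $l$ be a linear factor of $P$ of norm one, and let $\zeta$ be a zero of $l$ of norm one. Then $|l_1(\zeta)\cdots l_{2n}(\zeta)|\leq\epsilon$, so $l_i(\zeta)\approx0$ for some $i$. This means that $l\approx ul_i$ for a unit $u$. Each solution thus determines one of $(2n)^n$ lists of indices. If $P$ and $P'$ have the same list, then $P'\approx uP$ for a unit $u$. The hypothesis gives $u^2\approx1$, and hence $u\approx\pm1$.
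\end{proof}

\begin{theorem}\label{thm:volume}
If $\xi=se+w\in\Lambda$ and $w\neq0$, then
$$\vol\{y\in\cT:y\xi\in\Xi\}\ll q^{-m/(4n)}\|w\|^{-2}.$$
\end{theorem}

\begin{proof}
We may assume that $\|w\|^2>q^{-m}$ and, after translating by $\cT$, that $\xi\in\Xi$. Lemma \ref{lem:factor} then gives $\|Aw\|\geq\|w\|^2$.

For $y\in\cT$, the series $P_y(z):=\det(z-A)\beta_{y\xi}(z)$ is a polynomial of degree at most $n$. If $y\xi\in\Xi$, then \eqref{eq:factor} gives $P_y(z)P_y(-z)\equiv P_1(z)P_1(-z)\bmod\fp^m$. By Lemma \ref{lem:roots}, the sequence of numbers $\ip{A^ib}{yw}$ has $O(1)$ possible values up to an error $q^{-m/(2n)}$. These numbers determine the projection of $yw$ to the lattice in Lemma \ref{lem:frame}(i). The square of any remaining coordinate is determined by $\ip{yw}{yw}=\ip{w}{w}$. So $yw$ lies in one of $O(1)$ balls of radius $r:=q^{-m/(4n)}$.

It remains to bound the measure of $\{y:yw\in\mathbf{B}\}$ for one such ball $\mathbf{B}$. The set $I$ of $t\in\fo$ with $\det(1-tA)$ a unit has measure at least $\max(1-n/q,1/q)\gg1$. For $t,t'\in I$ we have $\Cay(tA)\in\cT$ and
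$$\Cay(tA)-\Cay(t'A)=2(t-t')(1-tA)^{-1}(1-t'A)^{-1}A.$$
For each $y\in\cT$, the set of $t\in I$ with $\Cay(tA)yw\in\mathbf{B}$ therefore has measure at most $r/\|Aw\|$. Integrating over $y$ and using the invariance of Haar measure gives $\vol\{y:yw\in\mathbf{B}\}\ll r\|w\|^{-2}$.
\end{proof}

\subsection{The test datum for $c\geq2$}
Put $m:=\lfloor c/2\rfloor$ and $m':=c-m$, so that $m\geq c/3$. Let $\psi$ be an additive character of $k$ with conductor $\fo$. Each $\tau\in\fg(\fo)$ defines a character of $K(m')/K(c)$ by
$$\psi_\tau(\Cay X):=\psi(\varpi^{-c}\tr(\tau X)).$$
It depends only on $\tau$ modulo $\fp^m$. Its restriction to $K_H(m')$ depends only on $A$. Let $\pi[\tau]\subseteq\pi$ and $\sigma[\tau]\subseteq\sigma$ be the corresponding eigenspaces, which are finite-dimensional.

\begin{lemma}\label{lem:principal}
For a local pair as in Definition \emph{\ref{def:stable}(iii)}, there is a stable $\tau$ with $\pi[\tau]\neq0$ and $\sigma[\tau]\neq0$.
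\end{lemma}

\begin{proof}
For $x\in\fp^{m'}$, write $\chi_i(1+x)=\psi(\varpi^{-c}\lambda_ix)$ and $\eta_j(1+x)=\psi(\varpi^{-c}\mu_jx)$ with $\lambda_i,\mu_j\in\fo$. By hypothesis every $\lambda_i\pm\mu_j$ is a unit. The trace form is unimodular and $\fg(\fo)=\fb(\fo)\oplus\fb_H(\fo)$. So there is a $\tau$ for which $\frac12\tr(\tau\,\cdot)$ restricts to the character $\lambda$ of $\fb$ and the character $\mu$ of $\fb_H$. Then $\tau\in\fb$ has diagonal part $\lambda$ and $A\in\fb_H$ has diagonal part $\mu$, so $\tau$ is stable.

The characters $\chi$ and $\psi_\tau$ agree on $B(k)\cap K(m')$. The induced representation thus contains a $\psi_\tau$-eigenvector supported on $B(k)K(m')$. The same argument applies to $\sigma$.
\end{proof}

\begin{lemma}\label{lem:heisenberg}
Let $\tau$ be stable with $\pi[\tau]\neq0$. There are a group $K(m)\subseteq J\subseteq K$ fixing $\tau$ modulo $\fp^m$ and a non-zero $J$-stable subspace $\kappa\subseteq\pi[\tau]$ such that
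$$\dim\kappa/\vol J\ll q^{cd},$$
and such that the character of $\kappa$ vanishes on $K_H(m)\setminus K_H(m')$.
\end{lemma}

\begin{proof}
We may change $\tau$ within its class modulo $\fp^m$. Suppose for the moment that it is regular semisimple over $k$. Its centralizer $\mathcal{Z}$ in $K$ is then commutative, and $J:=\mathcal{Z}K(m)$ preserves $\pi[\tau]$. Its centralizer $\mathfrak{z}$ in $\fg(\fo)$ is a direct summand of rank $\rk G$. For a proportion $\gg1$ of the $X\in\mathfrak{z}$, the determinant of $1-X$ is a unit and $\Cay X\in\mathcal{Z}$. The Cayley transform is injective modulo $\fp^m$, so $[J:K(m)]\gg q^{m\rk G}$. By \eqref{eq:dims}, we get $\vol J\gg q^{-2md}$.

If $c$ is even, let $\kappa$ be any $\mathcal{Z}$-eigenline in $\pi[\tau]$.

Now let $c=2m+1$. For $X\in\fg(\fo)$, define an operator on $\pi[\tau]$ by
$$E_X:=\psi(-\varpi^{m-c}\tr(\tau X))\,\pi(\Cay(\varpi^mX)).$$
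For $X',Y'\in\fp^m\fg(\fo)$ we have $\Cay X'\Cay Y'\equiv\Cay(X'+Y'+[X',Y'])$ modulo $\fp^{3m}$, and $3m\geq c$. It follows that $E_X$ depends only on $X$ modulo $\fp$, and that
$$E_XE_Y=\psi(\varpi^{-1}\tr(\tau[X,Y]))\,E_{X+Y}.$$
The radical $\mathfrak{r}$ of the alternating form appearing here is the centralizer of $\tau$ in $\fg(\F)$.

Replacing $\tau$ by $\tau+\varpi^mY$ multiplies $E_X$ by an arbitrary additive character of $X$. We can therefore arrange that
$$\pi_1:=\{\phi\in\pi[\tau]:E_X\phi=\phi\text{ for all }X\in\mathfrak{r}\}$$
is non-zero. A further change of $\tau$ modulo $\fp^{m+1}$ leaves the $E_X$ alone and makes $\tau$ regular semisimple.

The space $\pi_1$ is a representation of the Heisenberg group of $\fg(\F)/\mathfrak{r}$. The group $\mathcal{Z}$ preserves it, with $\pi(z)E_X\pi(z)^{-1}=E_{zXz^{-1}}$. In odd characteristic, the irreducible Heisenberg representation $\varrho$ extends to a genuine representation of the symplectic group \cite{Gerardin}. Hence $\pi_1=\varrho\otimes\pi_2$ for a representation $\pi_2$ of $\mathcal{Z}$. Let $\kappa$ be the tensor product of $\varrho$ with an eigenline in $\pi_2$.

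Since $\mathfrak{r}\supseteq\mathfrak{z}/\fp\mathfrak{z}$, we have $\dim\kappa\leq q^d$, which gives the stated bound. The trace of $E_X$ on $\varrho$ vanishes for $X\notin\mathfrak{r}$, and $\mathfrak{r}\cap\fh(\F)=0$ by Lemma \ref{lem:frame}(iii). This gives the last assertion.
\end{proof}

\begin{proposition}\label{prop:wild}
A local pair as in Definition \emph{\ref{def:stable}(iii)} with $c\geq2$ has a test datum of level $c$.
\end{proposition}

\begin{proof}
Take $\tau,J,\kappa$ from the last two lemmas. Put $\pi^0:=\kappa$, $\sigma^0:=\sigma[\tau]$, $U:=K_H(m)$ and $a:=\dim\kappa\cdot\vol K_H(m')$. Let $\cT$ be the centralizer of $A$ in $K_H$. Define $f$ by \eqref{eq:f}, so that (T1) holds.

Suppose that $h\in H(k)$ and $\ip{h\phi}{\phi}\neq0$ for some $\phi\in\kappa$. Then $\psi_\tau$ and its $h$-conjugate agree on $K(m')\cap hK(m')h^{-1}$. Passing to dual lattices gives
$$\tau-h\tau h^{-1}\in\fp^m\fg(\fo)+h\,\fp^m\fg(\fo)\,h^{-1},$$
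so $h\in U$ by Lemma \ref{lem:frame}(ii). On $U$, the character of $\kappa$ is supported on $K_H(m')$ and equals $\dim\kappa\cdot\psi_\tau$ there. This proves (T2).

Lemma \ref{lem:frame}(ii) also gives $J\cap K_H=U$. The function $f^\sharp$ is supported on $J$, and $f^\sharp(1)$ is at most the mean of $|f|$ over $U$. By Lemma \ref{lem:positive},
$$\int_{K_H}f^\sharp(hg)\,dh\leq\vol(U)f^\sharp(1)\leq a\,\frac{\dim\kappa}{\vol J}\ll a\,q^{cd}.$$
This is (T3). The integral vanishes unless $g\in K_HJ$, in which case $g^{-1}e\in\Xi$. Theorem \ref{thm:volume} with $\xi=g^{-1}e$ now gives (T4), because $m\geq c/3$.
\end{proof}

\begin{remark}
At primes with $c\geq2$, Definition \ref{def:stable}(iii) is used only through Lemma \ref{lem:principal}. Theorem \ref{thm:main} therefore allows any tempered pair at such a prime that satisfies the conclusion of that lemma, whether or not the groups split.
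\end{remark}

\section{Assembling the local estimates}\label{s:global}
Let $(\pi,\sigma)$, $\phi_S$ and $\varphi_S$ be as in Theorem \ref{thm:main}. Choose a test datum at each $\fp\mid\fq$, using Propositions \ref{prop:tame} and \ref{prop:wild}. In this section $U$, $\cT$ and $a$ denote the products of the local objects. Let $f^0$ be the product of $f_S$, the local test functions, and the functions $1_{K_\fp}$ at all other primes.

Tensor orthonormal bases of the spaces $\pi_\fp^0$ with $\phi_S$ and with spherical unit vectors, obtaining an orthonormal family $\{\phi_j\}$ in $\pi$. Define $\varphi_1,\ldots,\varphi_D\in\sigma$ likewise. Then \eqref{eq:L} and (T2) give
\begin{equation}\label{eq:periods}
\sum_{i,j}\Big|\int_{[H]}\phi_j\overline{\varphi_i}\Big|^2=Da\,\cL(\pi,\sigma)\,\alpha_S(\phi_S,\varphi_S).
\end{equation}
A bounded factor for each $\fp\mid\fq$ costs $O(Q^\varepsilon)$ in total, where $\varepsilon>0$ is arbitrary.

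\subsection{A relative trace inequality}
Let $f$ be the product of $f^0$ with a self-adjoint spherical Hecke operator at primes outside $S$ and $\fq$. Define $f^\sharp$ using the local functions $f_\fp^\sharp$ at $\fp\mid\fq$ and the absolute value of the remaining factor. For $\Gamma\subseteq G(F)$ stable under inversion and under both translations by $H(F)$, put
$$I(\Gamma,f):=\sum_{i}\int_{[H]}\int_{[H]}\overline{\varphi_i(x)}\varphi_i(y)\sum_{\gamma\in\Gamma}f(x^{-1}\gamma y)\,dx\,dy.$$

\begin{lemma}\label{lem:trace}
We have
$$|I(\Gamma,f)|\leq D\sup_{y\in[H]}\int_\cT\int_{[H]}\sum_{\gamma\in\Gamma}f^\sharp(x^{-1}\gamma yt)\,dx\,dt.$$
\end{lemma}

\begin{proof}
The function $\Upsilon:=\sum_i|\varphi_i|^2$ is right invariant under $U$ and $\cT$, and has integral $D$. Replace $(x,y)$ by $(xh_1,yh_2)$ and average over $h_1,h_2\in U$. The definition of $f^\sharp$ and the Cauchy--Schwarz inequality in $i$ give
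$$|I(\Gamma,f)|\leq\int_{[H]}\int_{[H]}\sqrt{\Upsilon(x)\Upsilon(y)}\sum_{\gamma\in\Gamma}f^\sharp(x^{-1}\gamma y)\,dx\,dy.$$
The kernel is symmetric in $x$ and $y$, so the square root may be replaced by $\Upsilon(y)$. Now replace $y$ by $yt$ and average over $t\in\cT$.
\end{proof}

\subsection{The amplifier}
Let $\fl\notin S$ be a prime of norm $l$ that does not divide $\fq$ and at which $G$ and $H$ split.

\begin{lemma}\label{lem:amplifier}
There is a real self-adjoint spherical function $u_\fl$ on $G(F_\fl)$ with the following properties.
\begin{itemize}
\item[(i)] Its eigenvalue on $\pi_\fl$ is at least $1/2$.
\item[(ii)] We have $\|u_\fl\|_1\ll l^{n-1}$, and elements of its support have operator norm at most $l^2$.
\item[(iii)] The restrictions of $u_\fl$ and $u_\fl*u_\fl$ to $H(F_\fl)$ have eigenvalues $O(l^{\vartheta-1/2})$ and $O(1)$ on $\sigma_\fl$, respectively.
\end{itemize}
\end{lemma}

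\begin{proof}
For a dominant coweight $\nu$, put $t_\nu:=l^{-\ip{\rho_G}{\nu}}1_{K\nu(\varpi)K}$ and $|\nu|:=\sum|\nu_i|$. By Macdonald's formula, the Satake transforms of the $t_\nu$ are related to Weyl orbit sums by a unitriangular matrix of fixed polynomials in $l^{-1}$ (see \cite{Gross}). The same holds for $H$.

Let $t:=t_{(1,0,\ldots,0)}$. Its support has one coset for each isotropic line modulo $\fl$, and $\ip{\rho_G}{(1,0,\ldots,0)}=(n-1)/2$. Hence $(t*t)(1)\geq1$ and $\|t\|_1\ll l^{(n-1)/2}$. One of $t$ and $t*t-(t*t)(1)1_K$ therefore has eigenvalue of absolute value at least $1/2$ on $\pi_\fl$. Let $u_\fl$ be that function with the appropriate sign. This gives (i) and (ii).

The function $u_\fl$ is a bounded combination of the $t_\nu$ with $1\leq|\nu|\leq2$, and its square is a bounded combination of those with $|\nu|\leq4$. The set $K\nu(\varpi)K\cap H(F_\fl)$ consists of at most two double cosets of $K_H$. Their coweights $\nu'$ have the same non-zero entries as $\nu$, up to sign, so $\ip{\rho_G}{\nu}-\ip{\rho_H}{\nu'}=|\nu|/2$. The eigenvalue of $t_\nu|_H$ on $\sigma_\fl$ is thus $O(l^{(\vartheta-1/2)|\nu|})$, which gives (iii).
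\end{proof}

\subsection{The subconvex bound}
\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $L$ be a fixed positive power of $Q$, to be chosen below. Let $\mathcal{A}$ be the sum of the $u_\fl$ over all primes as above with norm in $[L,2L]$. The splitting condition is at most quadratic, so for large $Q$ there are $\gg L/\log L$ such primes. For bounded $Q$, the argument below applies with $\mathcal{A}$ equal to the identity.

Let $f$ be the product of $f^0$ with $\mathcal{A}*\mathcal{A}$. It acts on $L^2(G(F)\backslash G(\A))$ as a positive operator of finite rank, with kernel $\sum_{\gamma\in G(F)}f(x^{-1}\gamma y)$. Discard everything orthogonal to $\pi$. Then (T1), Lemma \ref{lem:amplifier}(i) and \eqref{eq:periods} give
\begin{equation}\label{eq:spectral}
I(G(F),f)\gg Q^{-\varepsilon}L^2\,Da\,\cL(\pi,\sigma)\,\alpha_S(\phi_S,\varphi_S).
\end{equation}
Write $G(F)=\Gamma_0\sqcup\Gamma_1$, where $\Gamma_0:=\{\gamma:\gamma e=\pm e\}=H(F)\sqcup H(F)\gamma_0$.

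We first treat $\Gamma_0$. The element $\gamma_0$ normalizes $H$ and lies in each $K_\fl$. After unfolding the $x$-integral, the amplifier therefore acts on the $\varphi_i$ through its restriction to $H$. By Lemma \ref{lem:amplifier}(iii), it acts by a scalar of size $O(L+L^2L^{2\vartheta-1})$. Applying Lemma \ref{lem:trace} to $f^0$, unfolding again and using (T3), we obtain
\begin{equation}\label{eq:diagonal}
I(\Gamma_0,f)\ll L^{1+2\vartheta}D\sum_{\gamma\in\{1,\gamma_0\}}\int_{H(\A)}(f^0)^\sharp(h\gamma)\,dh\ll L^{1+2\vartheta}Da\,Q^{d+\varepsilon}.
\end{equation}

Next apply Lemma \ref{lem:trace} to $\Gamma_1$, and expand $\mathcal{A}*\mathcal{A}$ into $O(L^2)$ terms $u:=u_\fl*u_{\fl'}$. We may take $x$ and $y$ in $\Omega\times\prod_{\fp\notin S}K_{H,\fp}$, for a fixed compact set $\Omega\subseteq H(F_S)$. A contributing $\gamma$ then lies in a fixed compact set at $S$, in the support of $u$ at $\fl$ and $\fl'$, and in $K_\fp$ elsewhere. As $G(F)$ is discrete, each coset of $K_\fl K_{\fl'}$ in the support of $u$ accounts for $O(1)$ elements $\gamma$. Hence
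$$\sum_\gamma|u(\gamma)|\ll\|u\|_1\ll L^{2n-2}.$$

For each such $\gamma$, the rational vector $w(\gamma)$ is non-zero. The product of its norms at places not dividing $\fq$ is $O(L^4)$, by Lemma \ref{lem:amplifier}(ii). The product formula gives $\prod_{\fp\mid\fq}\|w(\gamma)\|_\fp^{-2}\ll L^8$. We also have $\|w(\gamma y_\fp)\|_\fp=\|w(\gamma)\|_\fp$. Using (T4) at every $\fp\mid\fq$ now yields
\begin{equation}\label{eq:offdiagonal}
I(\Gamma_1,f)\ll L^2\cdot L^{2n-2}\cdot L^8\,Da\,Q^{d-1/(12n)+\varepsilon}.
\end{equation}

Together, \eqref{eq:spectral}, \eqref{eq:diagonal} and \eqref{eq:offdiagonal} give
$$\cL(\pi,\sigma)\,\alpha_S(\phi_S,\varphi_S)\ll Q^{d+\varepsilon}\big(L^{2\vartheta-1}+L^{2n+6}Q^{-1/(12n)}\big).$$
Choose $L$ with $L^{2n+7-2\vartheta}=Q^{1/(12n)}$. The saving in the exponent of $Q$ is then
$$\frac{1-2\vartheta}{12n(2n+7-2\vartheta)}-\varepsilon,$$
which exceeds $\delta$ for small $\varepsilon$.
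\end{proof}

\subsection{An application to quadratic twists}
\begin{proof}[Proof of Corollary \ref{cor:twists}]
The ideal $\fq$ is odd, hence squarefree. On a split maximal torus of $H$, the spinor norm is the product of the coordinates modulo squares. At $\fp\mid\fq$, twisting therefore multiplies each unramified character $\eta_j$ by $\omega_\fp$, while the $\chi_i$ remain unramified. At the other primes outside $S$, the twist is unramified. So $(\pi,\sigma_\omega)$ is stable of level $\fq$ with $\vartheta=0$.

There are only finitely many possibilities for $\omega_S$. For each relevant one, fix unit vectors $\phi_S,\varphi_S$ with $\alpha_S(\phi_S,\varphi_S)\neq0$. Choose a single $f_S$ fixing all these $\phi_S$, and apply Theorem \ref{thm:main}.
\end{proof}

\end{document}
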